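# Confluent images of chainable continua are chainable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every confluent image of a chainable continuum is chainable, answering a question posed by Lelek in 1971. More generally, for every finite tree $T$, confluent images of $T$-like continua are $T$-like. We also prove that confluent maps preserve span zero, and that the pseudo-arc is the only nondegenerate hereditarily indecomposable continuum that is a continuous image of a chainable continuum. All these results follow from one theorem, which gives approximate sections of confluent maps onto tree-like continua satisfying a finiteness condition on branching.

## 1. Introduction

A *continuum* is a nonempty compact connected metric space, and a *map* is a continuous function. An *$\varepsilon$-map* is a map whose fibres have diameter less than $\varepsilon$. For a finite tree $T$, a continuum is *$T$-like* if it admits an $\varepsilon$-map into $T$ for every $\varepsilon>0$. As in [8], the image may be a proper subtree. A $[0,1]$-like continuum is called *chainable* or *arc-like*, and a continuous image of one is called *weakly chainable*. A continuum $X$ has *span zero* if every subcontinuum of $X\times X$ with equal coordinate projections meets the diagonal.

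Hoehn and Maldonado-Garcia [8] measure the complexity of a tree-like continuum by the simplest tree $T$ for which it is $T$-like. They construct indecomposable plane continua that are simple $(n+1)$-od-like but not simple $n$-od-like, although all their nondegenerate proper subcontinua are arcs. A long-standing problem about this hierarchy is whether a confluent map can increase complexity.

A surjective map $f\colon X\to Y$ of compact metric spaces is *confluent* (Charatonik [3]) if, for every continuum $M\subset Y$, every component of $f^{-1}(M)$ is mapped onto $M$. Monotone maps and open maps are confluent. So is every map of a continuum onto a hereditarily indecomposable continuum (Cook [4]). Lelek [12] asked:

> Is every confluent image of a chainable continuum chainable?

### Previous results

The answer is yes for monotone maps (Bing [2]) and for open maps (Rosenholtz [16]). McLean [13] proved that confluent images of tree-like continua are tree-like. Kawamura [10] proved that open maps preserve span zero.

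Chainable continua have span zero. Span zero continua are tree-like and weakly chainable (Oversteegen and Tymchatyn [15]), but need not be chainable (Hoehn [6]).

Bing [1] proved that the pseudo-arc is the only nondegenerate hereditarily indecomposable chainable continuum. Hoehn and Oversteegen [7] replaced "chainable" by "span zero" in this characterization, which was the main step in their classification of homogeneous plane continua. They asked in [7] whether "weakly chainable" suffices. To my knowledge, this question and Lelek's have remained open.

### New results

**Theorem 1.** *Let $f\colon X\to Y$ be a confluent map of continua.*

1. *If $X$ is chainable, then $Y$ is chainable.*
2. *More generally, if $X$ is $T$-like for a finite tree $T$, then $Y$ is $T$-like.*
3. *If $X$ has span zero, then $Y$ has span zero.*

For instance, the continua of [8] mentioned above are not even confluent images of simple $n$-od-like continua.

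**Theorem 2.** *Every hereditarily indecomposable continuous image of a $T$-like continuum is $T$-like. A nondegenerate continuum is a pseudo-arc if and only if it is hereditarily indecomposable and weakly chainable. Every nondegenerate confluent image of the pseudo-arc is a pseudo-arc.*

A nondegenerate continuum is *hereditarily equivalent* if it is homeomorphic to each of its nondegenerate subcontinua. Homogeneous continua and hereditarily equivalent continua were classified in the plane in [7] and [9]. The next result needs no planarity.

**Corollary 3.** *The pseudo-arc is the only nondegenerate weakly chainable homogeneous tree-like continuum. The arc and the pseudo-arc are the only weakly chainable hereditarily equivalent continua.*

To state the underlying theorem, call a family of continua a *bouquet* if its members have a common point and each member contains a point belonging to no other member. A continuum is hereditarily indecomposable exactly when it contains no bouquet with two members. A $T$-like continuum contains no bouquet with more members than $T$ has endpoints (Lemma 12).

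Every compact metric space embeds in the Hilbert space $E=\ell^2$.

**Theorem 4 (approximate sections).** *Let $Y$ be a tree-like continuum containing no infinite bouquet. Let $X\subset E$ be compact and let $f\colon X\to Y$ be confluent. For every $x_0\in X$ and $\varepsilon>0$ there is a map $s\colon Y\to E$ such that*

- *$s(f(x_0))=x_0$, and*
- *for every $y\in Y$ there is $x\in X$ with $\|s(y)-x\|<\varepsilon$ and $d(f(x),y)<\varepsilon$.*

This is an approximate analogue of Whyburn's theorem that dendrites lift, through any prescribed point, under light open maps [17]. The use of approximate right inverses to transfer span zero appears in [10].

### Plan of the proof

Fix a neighbourhood $U$ of the graph of $f$. We consider a minimal subcontinuum $K\subset Y$ over which the required sections of $U$ fail to exist, and assemble sections over $K$ from sections over its proper subcontinua.

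The difficulty is that arbitrarily many pieces may be needed, so errors could accumulate. We prevent this by changing from one piece to the next only over a small open set $N$ on which the fibres of $f$ are almost constant. There the error can be reset to zero. The bouquet hypothesis shows that each piece needs only finitely many exit points, all in $N$. Confluence lets us control a section at those exit points.

## 2. Sections over subcontinua

We use the following standard facts. See [14] for background on continua.

**(F1)** A tree-like continuum has finite open covers of arbitrarily small mesh whose nerves are trees. Its subcontinua are tree-like, and it is hereditarily unicoherent. Hence the intersection $[y,a]$ of all subcontinua containing two given points $y,a$ is a continuum.

**(F2)** In a compact metric space, if the component of a point $y$ lies in an open set $O$, then some clopen set contains $y$ and lies in $O$.

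**(F3)** A map from a closed subset of a metric space into $E$, or into a finite tree, extends over the whole space.

Throughout Sections 2 and 3, let $f\colon X\to Y$ be as in Theorem 4. Give $Y\times E$ the maximum metric. Distance to the empty set is taken to be infinite. Put
$$L=\{(f(x),x):x\in X\},\qquad L|A=L\cap(A\times E),\qquad L_y=f^{-1}(y).$$
The set $L$ is compact. A nonempty clopen set contains a component, so confluence gives:

**(C)** If $M\subset Y$ is a continuum, then every nonempty clopen subset of $L|M$ projects onto $M$.

Let $U\subset Y\times E$ be an arbitrary open set containing $L$, and write $U_y=\{e:(y,e)\in U\}$. A *section over* $A\subset Y$ is a map $\sigma\colon A\to E$ whose graph lies in $U$. It *passes through* $(y,e)$ if $\sigma(y)=e$.

A subcontinuum $K\subset Y$ is **good** (for $U$) if some section over $K$ passes through each given point of $L|K$. Singletons are good. Our goal is to prove that $Y$ is good.

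**Lemma 5 (tubes).** *Let $K$ be good. There are an open set $O\supset K$ in $Y$, maps $\sigma_1,\dots,\sigma_m\colon Y\to E$, and numbers $r_i>0$ such that the tubes*
$$W_i=\{(z,e)\in O\times E:\|e-\sigma_i(z)\|\le r_i\}$$
*lie in $U$ and cover $L|O$. In particular, every continuum contained in $O$ is good.*

*Proof.* For each $l\in L|K$, choose a section over $K$ through $l$ and extend it to a map $\sigma_l\colon Y\to E$. By compactness of $K$, there is $r_l>0$ such that the open set
$$O_l=\{z\in Y:\operatorname{dist}\big((z,\sigma_l(z)),(Y\times E)\setminus U\big)>r_l\}$$
contains $K$.

Finitely many of the open sets $\{(z,e):\|e-\sigma_l(z)\|<r_l\}$ cover $L|K$. The part of $L$ that they do not cover is compact, and its projection to $Y$ misses $K$. Let $O$ be the intersection of the corresponding sets $O_l$, with that projection removed. The tubes then have the stated properties.

Finally, if $(z,e)\in W_i$, then $\sigma_i+(e-\sigma_i(z))$ is a section over $O$ through $(z,e)$. ∎

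**Lemma 6 (adjusting and splicing).** *Let $\sigma$ be a section over a continuum $K$.*

(a) *Let $z\in K$, let $G$ be a neighbourhood of $z$, and let $e$ lie in the component of $U_z$ containing $\sigma(z)$. Then some section over $K$ passes through $(z,e)$ and equals $\sigma$ outside $G$.*

(b) *Let $y,a\in K$, and let $\tau$ be a section over $K$ with $\tau(z)=\sigma(z)$ for some $z\in[y,a]$. Then some section $\rho$ over $K$ satisfies $\rho(y)=\sigma(y)$ and $\rho(a)=\tau(a)$.*

*Proof.* (a) Components of the open set $U_z\subset E$ are path connected. Choose a path $\gamma\colon[0,1]\to U_z$ from $\sigma(z)$ to $e$. By compactness of $[0,1]$, we may shrink $G$ so that
$$(z',\sigma(z')+\gamma(t)-\gamma(0))\in U\qquad(z'\in G\cap K,\ 0\le t\le1).$$
Choose a map $\lambda\colon K\to[0,1]$ equal to $1$ at $z$ and to $0$ outside $G$. The section $\sigma+\gamma\circ\lambda-\gamma(0)$ works.

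(b) If $z=y$, take $\rho=\tau$. If $z=a$, take $\rho=\sigma$. Otherwise choose an open ball $B$ about $\sigma(z)$ and an open neighbourhood $G$ of $z$ in $K$ such that
$$y,a\notin G,\qquad G\times B\subset U,\qquad \sigma(G)\cup\tau(G)\subset B.$$
Every continuum containing $y$ and $a$ contains $z$. So $y$ and $a$ lie in different components of $K\setminus G$. By (F2), $K\setminus G$ is a disjoint union of closed sets $P_0\ni y$ and $P_1\ni a$.

Choose a map $\lambda\colon K\to[0,1]$ equal to $0$ on $P_0$ and to $1$ on $P_1$, and put $\rho=(1-\lambda)\sigma+\lambda\tau$. This map equals $\sigma$ on $P_0$, equals $\tau$ on $P_1$, and takes values in $B$ on $G$. ∎

The next lemma is where confluence enters.

**Lemma 7 (pinning).** *Let $K$ be good, let $F\subset K$ be finite, and let $V\subset E$ be an open set containing $L_a$ for every $a\in F$. Then through every point of $L|K$ there passes a section $\sigma$ over $K$ with $\sigma(F)\subset V$.*

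*Proof.* It suffices to treat $F=\{a\}$. Indeed, the conclusion in that case says exactly that $K$ is good for
$$U'=U\setminus\big(\{a\}\times(E\setminus V)\big).$$
This is again an open set containing $L$, so we can treat the points of $F$ in succession.

Call a section $\sigma$ over $K$ *pinned* if the component of $U_a$ containing $\sigma(a)$ meets $L_a$. Call a point $(z,e)\in U$ with $z\in K$ *blocked* if no pinned section passes through it. Since $K$ is good,
$$\text{no point of }L|\{a\}\text{ is blocked.}\tag{1}$$

Whether $(z,e)$ is blocked depends only on $z$ and on the component of $U_z$ containing $e$. This follows from Lemma 6(a). If $z\ne a$, we adjust on a neighbourhood missing $a$. If $z=a$, adjusting does not change the component containing the value at $a$.

Take $\sigma_i$ and $W_i$ from Lemma 5. For $z\in K$ define
$$I(z)=\{i\in\{1,\dots,m\}:(z,\sigma_i(z))\text{ is blocked}\}.$$
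The fibre of $W_i$ over $z$ is a ball in $U_z$. Hence
$$\text{a point }(z,e)\in W_i\text{ with }z\in K\text{ is blocked if and only if }i\in I(z).\tag{2}$$

We also have, for $y\in K$,
$$z\in[y,a]\quad\Longrightarrow\quad I(y)\subset I(z).\tag{3}$$
Indeed, if $i\notin I(z)$, then some pinned section $\tau$ has $\tau(z)=\sigma_i(z)$. Lemma 6(b) gives a section $\rho$ with $\rho(y)=\sigma_i(y)$ and $\rho(a)=\tau(a)$. This section is pinned, so $i\notin I(y)$.

Suppose that $L|K$ has a blocked point. Among its blocked points choose $(y,e)$ with $|I(y)|$ as large as possible. Put $I=I(y)$ and $M=[y,a]$.

We claim that a point $(z,e')\in (L|M)\cap W_i$ is blocked if and only if $i\in I$. If $i\in I$, the point is blocked by (3) and (2). Conversely, if it is blocked, then (3) and maximality give $I(z)=I$, and (2) gives $i\in I$.

Thus the sets of blocked and unblocked points of $L|M$ are, respectively,
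$$(L|M)\cap\bigcup_{i\in I}W_i\qquad\text{and}\qquad (L|M)\cap\bigcup_{i\notin I}W_i.$$
Both are closed in $L|M$. The first is therefore clopen, and it contains $(y,e)$. By (C) it contains a point over $a$, contradicting (1).

So a pinned section $\sigma$ passes through each $(y,e)\in L|K$. If $y=a$, then already $\sigma(a)\in L_a$. If $y\ne a$, use Lemma 6(a) on a neighbourhood of $a$ missing $y$ to arrange $\sigma(a)\in L_a$. In both cases $\sigma(a)\in V$. ∎

## 3. Proof of Theorem 4

In Lemmas 8–11, $K$ is a nondegenerate subcontinuum of $Y$. Open sets, closures, interiors and boundaries in $K$ are taken relative to $K$.

The first lemma is an elementary version of the Kuratowski–Fort principle that an upper semicontinuous compact-valued function has points of continuity.

**Lemma 8 (almost constant fibres).** *There are a nonempty open set $N\subset K$ and open balls $B_1,\dots,B_q\subset E$, with union $V$, such that $N\times V\subset U$ and*
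$$L_z\subset V,\qquad L_z\cap B_j\ne\emptyset\qquad(z\in N,\ 1\le j\le q).$$

*Proof.* Choose $r>0$ such that the $3r$-neighbourhood of $L$ lies in $U$. Cover $X$ by finitely many closed balls $D_j$ of radius $r$, and put
$$J(z)=\{j:L_z\cap D_j\ne\emptyset\}.$$
Choose $z_*\in K$ minimizing $|J(z_*)|$. The sets $f(X\cap D_j)$ are closed, so $J(z)\subset J(z_*)$ for all $z$ in some open neighbourhood $N$ of $z_*$ in $K$. By minimality, $J(z)=J(z_*)$ on $N$.

For $j\in J(z_*)$, let $B_j$ be the open ball of radius $2r$ concentric with $D_j$. For $z\in N$, these balls cover $L_z$ and each meets $L_z$. Every point of $B_j$ is at distance less than $3r$ from a point of $L_z\cap D_j$, so $N\times B_j\subset U$. ∎

Fix $N$, the balls $B_j$, and $V$ as in Lemma 8. The next lemma is where the bouquet hypothesis enters.

**Lemma 9 (finitely many exits).** *For each $y\in K$ there are a finite set $F\subset N\setminus\{y\}$ and a proper subcontinuum $H\subset K$ such that every subcontinuum of $K$ that contains $y$ and misses $F$ lies in $H$. In particular, $y\in H$.*

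*Proof.* The open set $N'=N\setminus\{y\}$ is nonempty because $K$ has no isolated points. For finite $F\subset N'$, let $H(F)$ be the closure of the union of all subcontinua of $K$ that contain $y$ and miss $F$. Then $H(F)$ is a continuum. We must show that $H(F)\ne K$ for some $F$.

Suppose not, and fix $z_0\in N'$. We construct continua $C_j\ni y$ in $K$ and points $z_j\in C_j\cap N'$, for $j\ge1$, such that
$$C_j\cap\{z_0,\dots,z_{j-1}\}=\emptyset,\qquad z_j\notin C_1\cup\dots\cup C_{j-1}.$$
At step $j$, the open set $N'\setminus(C_1\cup\dots\cup C_{j-1})$ contains $z_0$. Since $H(\{z_0,\dots,z_{j-1}\})=K$, this open set meets some continuum $C_j$ that contains $y$ and misses $z_0,\dots,z_{j-1}$. Choose $z_j$ in the intersection.

Now $z_j\in C_i$ exactly when $i=j$. So the $C_j$ form an infinite bouquet, a contradiction. ∎

**Lemma 10 (local sections).** *Suppose every proper subcontinuum of $K$ is good. For each $(y,e)\in L|K$ there are a closed neighbourhood $A$ of $y$ in $K$ and a section $\sigma$ over $A$ through $(y,e)$ such that*
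$$(z,\sigma(z))\in N\times V\qquad\text{for all }z\in\partial A.$$

*Proof.* Take $F$ and $H$ from Lemma 9. Since $H$ is good, Lemma 7 gives a section $\sigma$ over $H$ through $(y,e)$ with $\sigma(F\cap H)\subset V$. Assign arbitrary values in $V$ at the points of $F\setminus H$, and extend to a map $\sigma\colon K\to E$. The open set
$$O=\{z\in K:(z,\sigma(z))\in U\}$$
contains $H$.

Choose an open set $P\supset F$ with
$$\overline P\subset\big(N\cap\sigma^{-1}(V)\big)\setminus\{y\}.$$
The component of $y$ in $K\setminus P$ is a continuum missing $F$, so it lies in $H\subset O$. By (F2), there is a clopen subset $A$ of $K\setminus P$ with $y\in A\subset O$.

The set $A$ is closed in $K$, and $A\setminus\overline P$ is open in $K$. Hence $y\in\operatorname{int}A$ and $\partial A\subset\overline P$. So $A$ and $\sigma|_A$ have the required properties. ∎

**Lemma 11 (assembly).** *If every proper subcontinuum of $K$ is good, then $K$ is good.*

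*Proof.* Write $\operatorname{seg}(e,e')$ for the line segment joining $e,e'\in E$.

*Step 1: a uniform family of patches.* For each $l\in L|K$ take $(A_l,\sigma_l)$ from Lemma 10. By compactness, choose $r_l>0$ such that, in $K\times E$,

- the $3r_l$-neighbourhood of the graph of $\sigma_l$ lies in $U$, and
- the $3r_l$-neighbourhood of the graph of $\sigma_l|_{\partial A_l}$ lies in $N\times V$.

Finitely many of the open sets
$$\{(z,e):z\in\operatorname{int}A_l,\ \|e-\sigma_l(z)\|<r_l\}$$
cover $L|K$. Index the corresponding data by $i=1,\dots,m$. A *patch* is a pair $(A_i,\sigma_i+c)$, where $c\in E$ is a constant with $\|c\|<r_i$. Some patch passes through each point of $L|K$.

We claim there is $\delta>0$ with the following property. If $(A,\sigma)$ is a patch, $Q\subset K$ has diameter less than $\delta$, and $z\in Q\cap A$, then:

(i) $Q\times\operatorname{seg}(\sigma(z),\sigma(z'))\subset U$ for every $z'\in Q\cap A$;

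(ii) if $Q\not\subset A$, then $Q\subset N$ and $\sigma(z)\in V$.

To prove the claim, put $r=\min_i r_i$. Choose $0<\eta<r$ such that, for each $i$, points of $A_i$ at distance less than $\eta$ have $\sigma_i$-values at distance less than $r$. The compact set $\{z\in A_i:\operatorname{dist}(z,\partial A_i)\ge\eta\}$ is disjoint from $\overline{K\setminus A_i}$. Choose $0<\delta<\eta$ smaller than the distance between these two sets, for every $i$.

Let $(A,\sigma)=(A_i,\sigma_i+c)$. In (i), every point of $Q\times\operatorname{seg}(\sigma(z),\sigma(z'))$ is within $2r_i$ of $(z,\sigma_i(z))$, and so lies in $U$. In (ii), there is $z''\in\partial A_i$ with $d(z,z'')<\eta$. Every point of $Q\times\{\sigma(z)\}$ is within $2r_i$ of $(z'',\sigma_i(z''))$, and so lies in $N\times V$. This proves the claim.

*Step 2: propagation along a tree.* Fix $(y_0,e_0)\in L|K$. Choose a finite cover $\{G_v\}$ of $K$ by nonempty open sets, of mesh less than $\delta/2$, whose nerve is a tree. Root the tree at a vertex $o$ with $y_0\in G_o$. Choose points $z_v\in G_v$, with $z_o=y_0$.

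Working outward from the root, we assign to each vertex $v$ a patch $(A^v,\sigma^v)$ with $z_v\in A^v$, and put $e_v=\sigma^v(z_v)$. At the root, take a patch through $(y_0,e_0)$.

Suppose $v$ has been treated and $w$ is a child of $v$. The set $Q=G_v\cup G_w$ has diameter less than $\delta$. There are two cases.

- If $z_w\in A^v$, assign the same patch to $w$.
- If $z_w\notin A^v$, then (ii) gives $Q\subset N$ and $e_v\in B_j$ for some $j$. By Lemma 8, there is a point $e\in L_{z_w}\cap B_j$. Assign to $w$ a patch through $(z_w,e)$.

In both cases
$$(G_v\cup G_w)\times\operatorname{seg}(e_v,e_w)\subset U.\tag{4}$$
In the first case this is (i). In the second, it holds because the segment lies in $B_j$ and $N\times B_j\subset U$. Since the nerve is a tree, (4) holds for every pair of adjacent vertices. By (i), we also have $G_v\times\{e_v\}\subset U$ for every $v$.

*Step 3: interpolation.* Let $\{\lambda_v\}$ be a partition of unity subordinate to $\{G_v\}$, and define
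$$s(z)=\sum_v\lambda_v(z)e_v.$$
Each point of $K$ lies either in exactly one member of the cover or in exactly two adjacent members. By Step 2, $s$ is therefore a section over $K$. Moreover, $s(y_0)$ is joined to $e_0$ by a segment in $U_{y_0}$. Lemma 6(a) gives a section over $K$ through $(y_0,e_0)$. ∎

**Proof of Theorem 4.** Suppose $Y$ is not good. The intersection of a nonempty chain of non-good subcontinua is a continuum, and it is not good. Indeed, if it were good, its neighbourhood $O$ from Lemma 5 would contain a member of the chain by compactness, and that member would be good.

By Zorn's lemma, there is a minimal non-good subcontinuum $K$. It is nondegenerate and all its proper subcontinua are good. This contradicts Lemma 11.

So $Y$ is good for every open $U\supset L$. Take $U$ to be the open $\varepsilon$-neighbourhood of $L$, and let $s$ be a section over $Y$ through $(f(x_0),x_0)$. ∎

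## 4. Proofs of the applications

**Lemma 12.**

(a) *If $f\colon X\to Y$ is confluent and $Y$ contains a bouquet, then $X$ contains a bouquet of the same cardinality.*

(b) *If a tree $T$ has $k$ endpoints, then a $T$-like continuum contains no bouquet with $k+1$ members.*

(c) *A continuum with span zero contains no bouquet with three members.*

*Proof.* In each part, let $\{C_i\}$ be a bouquet with common point $y$, and choose $z_i\in C_i$ lying in no other member.

(a) Fix $x\in f^{-1}(y)$, and let $D_i$ be the component of $f^{-1}(C_i)$ containing $x$. By confluence, $D_i$ contains a point over $z_i$. That point lies in no other $D_j$.

(b) Suppose there are $k+1$ members. Take an $\varepsilon$-map $g$ into $T$, where $\varepsilon<\min_{i\ne j}\operatorname{dist}(z_i,C_j)$. The tree is the union of the $k$ possibly degenerate arcs from $g(y)$ to its endpoints. So for some $i\ne j$, the point $g(z_i)$ lies on the arc from $g(y)$ to $g(z_j)$. That arc lies in $g(C_j)$, contradicting the choice of $\varepsilon$.

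(c) This is the standard argument that triods have positive span. For $i=1,2,3$, let $R_i=\{z_i\}\times\bigcup_{j\ne i}C_j$, and let $R_i'$ be obtained from $R_i$ by exchanging coordinates. For $i\ne j$, the continua $R_i$ and $R_j'$ meet at $(z_i,z_j)$. The union of the six sets is therefore a continuum. It has equal projections and misses the diagonal. ∎

We record a compactness property of approximate sections. In the setting of Theorem 4, let $s_n$ be a map obtained with $\varepsilon=1/n$. Each $s_n(Y)$ is compact and lies within $1/n$ of $X$, so
$$X^*=X\cup\bigcup_n s_n(Y)$$
is compact. Moreover, along any subsequence,
$$y_n\to y\ \text{ and }\ s_n(y_n)\to x\quad\Longrightarrow\quad x\in X\ \text{ and }\ f(x)=y.\tag{5}$$

**Proof of Theorem 1.** In each case $X$ is tree-like; for span zero this is proved in [15]. By McLean's theorem [13], its confluent image $Y$ is tree-like. By Lemma 12, $Y$ contains no infinite bouquet. Embed $X$ in $E$ and take the maps $s_n$ above.

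*Parts 1 and 2.* Let $\varepsilon>0$. Since $X$ is $T$-like and $f$ is uniformly continuous, there is a map $h\colon X\to T$ such that
$$h(x)=h(x')\quad\Longrightarrow\quad d(f(x),f(x'))<\varepsilon\qquad(x,x'\in X).$$
Extend it to a map $h\colon E\to T$. We claim that $h\circ s_n\colon Y\to T$ is an $\varepsilon$-map for some $n$.

If not, then for each $n$ there are $y_n,y_n'\in Y$ with
$$d(y_n,y_n')\ge\varepsilon,\qquad h(s_n(y_n))=h(s_n(y_n')).$$
Pass to a subsequence along which $y_n$, $y_n'$, $s_n(y_n)$, $s_n(y_n')$ converge to $y$, $y'$, $x$, $x'$, respectively. By (5), $x,x'\in X$ and $d(f(x),f(x'))=d(y,y')\ge\varepsilon$. By continuity, $h(x)=h(x')$. This contradicts the choice of $h$.

Hence $Y$ is $T$-like. Part 1 is the case $T=[0,1]$.

*Part 3.* Let $Z\subset Y\times Y$ be a continuum with equal projections. The continua $(s_n\times s_n)(Z)\subset X^*\times X^*$ also have equal projections. A subsequence converges in the Hausdorff metric to a continuum $Z_\infty$ with equal projections. By (5),
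$$Z_\infty\subset X\times X,\qquad (f\times f)(Z_\infty)\subset Z.$$
Since $X$ has span zero, $Z_\infty$ contains a point $(x,x)$. Then $(f(x),f(x))\in Z$. ∎

**Proof of Theorem 2.** A map of a continuum onto a hereditarily indecomposable continuum is confluent [4]. The first assertion therefore follows from Theorem 1.

In particular, a nondegenerate hereditarily indecomposable weakly chainable continuum is chainable. By Bing's characterization [1], it is a pseudo-arc. The converse is immediate.

Finally, a confluent image of the pseudo-arc contains no two-member bouquet, by Lemma 12(a). It is thus hereditarily indecomposable and weakly chainable, so it is a point or a pseudo-arc. ∎

**Proof of Corollary 3.** Every homogeneous tree-like continuum is hereditarily indecomposable (Krupski and Prajs [11]). A decomposable hereditarily equivalent continuum is an arc (Henderson [5]), and an indecomposable one is clearly hereditarily indecomposable. Now apply Theorem 2. That the arc and the pseudo-arc have the stated properties is classical; see [7, 9]. ∎

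## 5. The hypotheses and remaining questions

Tree-likeness cannot be dropped from Theorem 4. The double covering of the circle is confluent, and the circle contains no infinite bouquet. But a sufficiently accurate approximate section would give a right homotopy inverse to a map of degree two.

Confluence cannot be dropped from Theorem 1(1), even when $Y$ is tree-like and contains no three-member bouquet. Hoehn's non-chainable continuum of span zero [6] has both properties, and it is a continuous image of a chainable continuum by [15].

I do not know whether the bouquet hypothesis can be removed from Theorem 4. The unrestricted classification problems for homogeneous tree-like continua and for hereditarily equivalent continua are not settled here. Corollary 3 shows that any new example of either kind must fail to be a continuous image of the pseudo-arc.

## References

1. R. H. Bing, *Concerning hereditarily indecomposable continua*, Pacific J. Math. 1 (1951), 43–51.
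2. R. H. Bing, *Snake-like continua*, Duke Math. J. 18 (1951), 653–663.
3. J. J. Charatonik, *Confluent mappings and unicoherence of continua*, Fund. Math. 56 (1964), 213–220.
4. H. Cook, *Continua which admit only the identity mapping onto non-degenerate subcontinua*, Fund. Math. 60 (1967), 241–249.
5. G. W. Henderson, *Proof that every compact decomposable continuum which is topologically equivalent to each of its nondegenerate subcontinua is an arc*, Ann. of Math. 72 (1960), 421–428.
6. L. C. Hoehn, *A non-chainable plane continuum with span zero*, Fund. Math. 211 (2011), 149–174.
7. L. C. Hoehn and L. G. Oversteegen, *A complete classification of homogeneous plane continua*, Acta Math. 216 (2016), 177–216; arXiv:1409.6324.
8. L. C. Hoehn and H. A. Maldonado-Garcia, *Combinatorial $n$-od covers of graphs*, arXiv:2506.11979 (2025).
9. L. C. Hoehn and L. G. Oversteegen, *A complete classification of hereditarily equivalent plane continua*, Adv. Math. 368 (2020), 107131; arXiv:1812.08846.
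10. K. Kawamura, *On some properties on span*, J. Math. Soc. Japan 40 (1988), no. 4.
11. P. Krupski and J. R. Prajs, *Outlet points and homogeneous continua*, Trans. Amer. Math. Soc. 318 (1990), 123–141.
12. A. Lelek, *Some problems concerning curves*, Colloq. Math. 23 (1971), 93–98.
13. T. B. McLean, *Confluent images of tree-like curves are tree-like*, Duke Math. J. 39 (1972), 465–473.
14. S. B. Nadler, Jr., *Continuum Theory: An Introduction*, Marcel Dekker, 1992.
15. L. G. Oversteegen and E. D. Tymchatyn, *On span and weakly chainable continua*, Fund. Math. 122 (1984), 159–174.
16. I. Rosenholtz, *Open maps of chainable continua*, Proc. Amer. Math. Soc. 42 (1974), 258–264.
17. G. T. Whyburn, *Analytic Topology*, Amer. Math. Soc. Colloq. Publ. 28, 1942.
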